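\documentclass[12pt, oneside]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[scale=0.8]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\Comp}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ell}{\mathrm{Ell}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Kzero}{\mathrm K_0}
\newcommand{\tK}{\underline{\mathrm K}}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\M}{\mathrm M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
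\newcommand{\cZ}{\mathcal Z}
\newcommand{\CF}{\mathrm C^*_{\mathrm{red}}(\mathbf F_2)}

\begin{document}

\title{A classification of exact tracially AF algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Simple separable unital exact tracially AF algebras with the UCT, nuclear or not and $\cZ$-absorbing or not, are classified by the Elliott invariant together with the Morita equivalence class modulo nuclear maps. The two invariants can be prescribed independently. Absorption of $\cZ$ depends only on the second one, and it does not follow from Property $\Gamma$ with respect to every state.
\end{abstract}

\maketitle

\section{Introduction}

Following Lin (\cite{LinTAF}), a simple separable unital C*-algebra $A$ is called tracially AF (TAF) when, given a finite subset $\cF$, a number $\eps>0$ and a positive element $a\neq0$, one can find a finite-dimensional subalgebra $E\neq 0$ whose unit $p$ has these properties:
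\begin{enumerate}
\item $p$ commutes with $\cF$ up to $\eps$;
\item $p\cF p$ lies within $\eps$ of $E$;
\item the hereditary subalgebra $\overline{aAa}$ contains a projection equivalent to $1-p$.
\end{enumerate}

Nuclear TAF algebras satisfying the Universal Coefficient Theorem (UCT) are determined by the Elliott invariant (\cite{LinDuke}). D\u{a}d\u{a}rlat classified the \emph{nuclear} homomorphisms out of an exact TAF algebra with the UCT (\cite{Dad04}), but an isomorphism between non-nuclear algebras is never such a map. The Elliott invariant is in fact insufficient for exact TAF algebras, as they need not be nuclear (\cite{Dad00}). Niu and Wang (\cite{NW}) showed that they need not even absorb the Jiang--Su algebra $\cZ$, whereas nuclear TAF algebras always do (\cite{MS}). Further examples were given by Fu and Lin (\cite{FL}). So the two structural hypotheses of the Elliott program, nuclearity and $\cZ$-absorption, both fail in this class.

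In this paper we classify all exact TAF algebras with the UCT (Theorem \ref{main-thm}). The missing invariant is the Morita equivalence class \emph{modulo nuclear maps}. It is trivial precisely for nuclear algebras, and it is unchanged when a nuclear ideal is divided out. It is also completely independent of K-theory: any Elliott invariant of a TAF algebra can be combined with the class of any unital exact UCT algebra, in exactly one way. We also classify all unital homomorphisms between these algebras (Theorem \ref{maps}). Some consequences do not mention the new invariant at all. For instance, every automorphism of the Elliott invariant lifts to an automorphism of the algebra, and Morita equivalent algebras with the same Elliott invariant are isomorphic (Corollary \ref{aut}).

The classification locates the obstruction to $\cZ$-absorption: a TAF algebra of this kind absorbs $\cZ$ if and only if some algebra in its class modulo nuclear maps does. Niu and Wang detected the obstruction with a single state. They proved that a $\cZ$-absorbing algebra has Property $\Gamma$ with respect to each state $\rho$, meaning that $\rho(u_n)\to0$ for some central sequence of unitaries $(u_n)$, and they proposed to investigate how $\cZ$-absorption is related to central sequences in von Neumann algebras. We show that the converse of their result is false, even for exact TAF algebras with the UCT.

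Isomorphism and classification theorems for non-nuclear algebras have recently been obtained for reduced free products, by Hirshberg and Phillips (\cite{HP}), Shlyakhtenko (\cite{Shl}), Elliott, Li and Niu (\cite{ELN}), and Nawata (\cite{Naw}). There the non-nuclearity is visible to the trace. In a TAF algebra it is confined to corners of arbitrarily small trace, and the methods are different.

Our main tool is D\u{a}d\u{a}rlat's classification of nuclear maps, combined with two ideas from the nuclear theory: the truncation of quasidiagonal representations (\cite{DE}), and Lin's device of absorbing a tracially small summand into a large finite-dimensional one. The new point is a cancellation theorem for nuclear summands of non-nuclear maps (Proposition \ref{unique}). The inductive limits in \ref{sec-range} are modelled on those of \cite{Dad00}, and the spectral gap argument in \ref{sec-Z} is a Hilbert module version of the one in \cite{NW}.

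\section{The main theorem and its proof}

C*-algebras are separable, except for algebras of adjointable operators and sequence algebras. Tensor products are minimal, $H=\ell^2$, and $\cK=\cK(H)$. We abbreviate ``unital completely positive'' and ``completely positive contractive'' to u.c.p.\ and c.p.c.

Denote by $\cC$ the class of unital exact C*-algebras satisfying the UCT, and by $\cT$ the class of simple infinite-dimensional TAF algebras in $\cC$. (The UCT is not automatic for exact TAF algebras; see Theorem 9.6 of \cite{MA}.) For $A\in\cT$, write
$$\Ell(A)=(\Kzero(A),\Kzero(A)^+,[1_A],\mathrm K_1(A)),$$
and write $\tK(A)$ for the total K-theory. Morphisms of total K-theory are assumed to respect the Bockstein operations; on $\cC$ they all come from $\KK$ (\cite{DL}). Such a morphism is called \emph{positive} if it preserves the order and the unit on $\Kzero$.

We use the following facts freely (\cite{LinTAF}, \cite{LinBook}). Algebras in $\cT$ are quasidiagonal, have real rank zero and stable rank one, and have strict comparison of projections by traces. The class $\cT$ is closed under passing to matrix algebras and non-zero unital corners. Given finitely many non-zero projections $r_i$ and $N\in\mathbb N$, there is a non-zero projection $e$ with $N[e]\leq[r_i]$ for all $i$. Finally, by the range theorem of \cite{EG}, each member of $\cT$ has the Elliott invariant of a nuclear member of $\cT$.

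\subsection{Morita equivalence modulo nuclear maps}

Let $A$ and $B$ be unital. A \emph{representation of $A$ over $B$} is a homomorphism $\phi\colon A\to\cL(\cE)$, not necessarily unital, where $\cE$ is a countably generated Hilbert $B$-module. A homomorphism $A\to B$ is a representation on $\cE=B$. If $\psi$ is a representation of $B$ over $C$ on $\cE'$, the composite $\psi\circ\phi$ is the representation $a\mapsto\phi(a)\otimes1$ on $\cE\otimes_\psi\cE'$.

A completely positive map $\theta\colon A\to\cL(\cE)$ is \emph{weakly nuclear} if all its coefficient maps
$$A\ni a\mapsto(\langle\xi_i,\theta(a)\xi_j\rangle)_{i,j}\in\M_n(B),\quad \xi_1,\dots,\xi_n\in\cE,$$
are nuclear. Maps into $\mathrm B(H)\otimes1\subseteq\cL(H_B)$, where $H_B=H\otimes B$, are called \emph{scalar}, and they are weakly nuclear. A scalar representation is \emph{ample} if it is an infinite multiple of $\sigma_0\oplus0$, with $\sigma_0$ faithful and unital and $0$ acting on a non-zero space. We need the Kasparov--Voiculescu theorem in the following form (\cite{Kas}, \cite{Sk}, \cite{DE}):
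\begin{itemize}
\item[(KV)] If $\sigma$ is ample and $\nu$ is a weakly nuclear representation, there are unitaries $u_n$ such that $u_n(\nu\oplus\sigma)(a)u_n^*-\sigma(a)$ is compact and tends to $0$ in norm, for each $a\in A$.
\end{itemize}

\begin{defn}
A representation $\phi\colon A\to\cL(\cE)$ is \emph{essentially nuclear} if there is a weakly nuclear c.p.c.\ map $\theta$ such that $\phi-\theta$ takes values in $\cK(\cE)$.

Two representations $\phi$ and $\psi$ \emph{agree modulo nuclear maps}, written $[\phi]=[\psi]$, if $\phi\oplus\sigma$ and $\psi\oplus\sigma$ are approximately unitarily equivalent for an ample $\sigma$.
\end{defn}

By (KV), the choice of $\sigma$ does not matter, and adding a weakly nuclear summand to $\phi$ does not change $[\phi]$. Every homomorphism $A\to B$ is essentially nuclear: take $\theta=0$. We shall see in Lemma \ref{category} that the classes of essentially nuclear representations are the morphisms of a category with objects $\cC$.

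\begin{defn}
Algebras $A,B\in\cC$ are \emph{Morita equivalent modulo nuclear maps}, written $A\sim B$, if they are isomorphic in this category. That is, there are essentially nuclear representations $\phi$ of $A$ over $B$ and $\psi$ of $B$ over $A$ with $[\psi\circ\phi]=[\id_A]$ and $[\phi\circ\psi]=[\id_B]$.
\end{defn}

We can now state the main theorem.

\begin{thm}\label{main-thm}
\leavevmode
\begin{enumerate}
\item Two algebras $A,B\in\cT$ are isomorphic if and only if $\Ell(A)\cong\Ell(B)$ and $A\sim B$.
\item For any $A_0\in\cT$ and any $C\in\cC$, there is $A\in\cT$ with $\Ell(A)\cong\Ell(A_0)$ and $A\sim C$.
\item An algebra $A\in\cT$ absorbs $\cZ$ if and only if $A\sim C$ for some $\cZ$-absorbing $C\in\cC$. If $A\sim V\otimes\CF$ with $V\in\cC$, then $A$ absorbs $\cZ$ if and only if $V$ does.
\item There is $A\in\cT$ which has Property $\Gamma$ with respect to each of its states and does not absorb $\cZ$.
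\end{enumerate}
\end{thm}

Thus the set of isomorphism classes in $\cT$ is the Cartesian product of the set of isomorphism classes of nuclear members of $\cT$ with $\cC/\!\sim$. (Note that $\CF\in\cC$ by \cite{Cuntz}, and that $\cC$ is closed under tensor products.) Here are some illustrations of the relation $\sim$.

\begin{example}
Morita equivalent algebras in $\cC$ are equivalent modulo nuclear maps. One has $A\sim\Comp$ if and only if $[\id_A]=[0]$, that is, if and only if $A$ is nuclear. So the nuclear case of Theorem \ref{main-thm}(1) is Lin's theorem. If $I$ is a nuclear ideal of $D$ and $D,D/I\in\cC$, then $D\sim D/I$ (Lemma \ref{ideal}).
\end{example}

\begin{example}
Let $D\in\cC$ be residually finite-dimensional (RFD), and let $(\pi_n)$ be a sequence of unital finite-dimensional representations of $D$, every tail of which is separating. The construction of \cite{Dad00} and \cite{NW} produces the limit $A$ of matrix algebras over $D$ under the maps $x\mapsto\diag(x,\pi_n(x))$. By the results at the beginning of \ref{sec-range}, one has $A\in\cT$ and $A\sim D$. Hence $A$ is determined by $\Ell(A)$ and by any one quotient $D/I\in\cC$ with $I$ nuclear. All other choices in the construction are irrelevant.
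\end{example}

\subsection{Composition modulo nuclear maps}

\begin{lem}\label{normal}
Let $A\in\cC$, let $\phi$ be an essentially nuclear representation of $A$ over $B$, and let $\sigma$ be ample. Then $\phi\oplus\sigma$ is unitarily equivalent to a representation on $H_B$ which differs from $\sigma$ by compact operators.
\end{lem}
\begin{proof}
Identify the module of $\phi\oplus\sigma$ with $H_B$, by Kasparov's stabilization theorem. Modulo compact operators, $\phi\oplus\sigma$ is an extension with a weakly nuclear lifting. So it has a class in $\mathrm{Ext}_{\mathrm{nuc}}(A,B)\cong\KK^1_{\mathrm{nuc}}(A,B)$ (see \cite{KN}). The extension splits, so the image of this class in $\KK^1(A,B)$ is zero. As $A$ satisfies the UCT, the map $\KK^1_{\mathrm{nuc}}(A,B)\to\KK^1(A,B)$ is bijective (\cite{Sk}), and the class itself is zero. This means that there are weakly nuclear representations $\nu_1$ and $\nu_2$ such that $\phi\oplus\sigma\oplus\nu_1$ is unitarily equivalent to $\nu_2$ modulo compact operators. Add $\sigma$ to both sides and apply (KV).
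\end{proof}

\begin{lem}\label{category}
Let $A,B,C\in\cC$, and let $\phi$ and $\psi$ be essentially nuclear representations of $A$ over $B$ and of $B$ over $C$. Then $\psi\circ\phi$ is essentially nuclear, and $[\psi\circ\phi]$ depends only on $[\phi]$ and $[\psi]$.
\end{lem}
\begin{proof}
On elementary tensors, a coefficient map of a composite is a coefficient map of the first factor followed by a compression of an amplified coefficient map of the second. So a composite is weakly nuclear as soon as one factor is. Therefore adding ample summands to $\phi$ and $\psi$ only adds a weakly nuclear summand to $\psi\circ\phi$. Also, direct summands of essentially nuclear representations are essentially nuclear.

Unitaries of the form $u\otimes1$ now show that $[\psi\circ\phi]$ depends on $\phi$ only through $[\phi]$. For the rest we may assume, by Lemma \ref{normal}, that $\phi=\sigma+k$ with $k(A)\subseteq\cK\otimes B$. For any representation $\psi\colon B\to\cL(\cE')$, put
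$$\chi_\psi(a)=\sigma(a)\otimes1+(\id\otimes\psi)(k(a))\in\cL(H\otimes\cE').$$
This is the direct sum of $\psi\circ\phi$ and the weakly nuclear representation $\sigma\otimes(1-\psi(1))$. If $u_n\psi(\cdot)u_n^*\to\psi'$ pointwise, then $(1\otimes u_n)\chi_\psi(\cdot)(1\otimes u_n)^*\to\chi_{\psi'}$ pointwise. Hence $[\psi\circ\phi]$ depends on $\psi$ only through $[\psi]$.

Finally, by Lemma \ref{normal} we may assume that $\psi$ differs from a scalar representation $\sigma'$ by compact operators. Then $\chi_\psi$ differs by compact operators from the scalar representation $\chi_{\sigma'}$, and so it is essentially nuclear.
\end{proof}

\begin{lem}\label{ideal}
Let $q\colon D\to C$ be a surjection between algebras in $\cC$ whose kernel $I$ is nuclear. Then $[q]$ is invertible.
\end{lem}
\begin{proof}
As $D$ is exact and $I$ is nuclear, $q$ has a u.c.p.\ section $s$ (\cite{EH}). Let $\Pi\colon C\to\cL(\cE)$ be its Stinespring dilation, so that $\cE=C\otimes_sD=D\oplus\cE'$. The submodule $\cE'$ is generated by the vectors $c\otimes1-1\otimes s(c)$, whose inner products lie in $I$. Hence $\cE'\subseteq\cE I$. The compression of $\Pi$ to $\cE'$ is weakly nuclear, as its coefficients take values in matrix algebras over $I$. The projection onto the summand $D$ is compact. So $\Pi$ is essentially nuclear, and $q\circ\Pi\cong\id_C$.

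The representations $\phi_0=\Pi\circ q$ and $\phi_1=\id_D\oplus0$ on $\cE$ agree modulo the ideal $J=\{T\in\cL(\cE):T\cE\subseteq\cE I\}$. Choose positive contractions $h_n\in J$ which asymptotically commute with $\phi_0(D)$ and $\phi_1(D)$, and such that $(1-h_n)(\phi_0(d)-\phi_1(d))\to0$ for $d\in D$. With $k_n=(1-h_n^2)^{1/2}$, the matrices
$$U_n=\begin{pmatrix}k_n&h_n\\-h_n&k_n\end{pmatrix}$$
are unitaries on $\cE\oplus\cE I$, and
$$U_n\big(\phi_0(d)\oplus\phi_1(d)|_{\cE I}\big)U_n^*\to\phi_1(d)\oplus\phi_0(d)|_{\cE I},\quad d\in D.$$
Representations on $\cE I$ are weakly nuclear. Therefore $[\Pi\circ q]=[\id_D]$.
\end{proof}

\subsection{Nuclear summands can be cancelled}

Fix $A,B\in\cT$. An \emph{approximate morphism} is an asymptotically multiplicative sequence $\phi=(\phi_n)$ of c.p.c.\ maps $A\to B\otimes\cK$ such that each $\phi_n(1)$ is a projection. The last condition can always be arranged by a perturbation which tends to zero and preserves nuclearity, and we do so without comment. Finitely many terms of a sequence may be ignored. Homomorphisms are regarded as constant sequences. We use the following terms.
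\begin{itemize}
\item $\phi$ is \emph{nuclear} if every $\phi_n$ is nuclear.
\item $\phi\approx\psi$ if there are partial isometries $v_n$ from $\phi_n(1)$ to $\psi_n(1)$ such that $v_n\phi_n(a)v_n^*-\psi_n(a)\to0$ for all $a\in A$.
\item $\phi\equiv\psi$ if $\phi\oplus\eta\approx\psi\oplus\theta$ for some nuclear $\eta$ and $\theta$.
\item For a sequence $r=(r_n)$ of non-zero projections of $B$, $\phi$ is \emph{$r$-small} if $[\phi_n(1)]\leq[r_n]$ for all $n$.
\end{itemize}
An approximate morphism defines a homomorphism into $\prod(B\otimes\cK)/\bigoplus(B\otimes\cK)$, and hence a map
$$\phi_*\colon\tK(A)\to\prod\tK(B)\Big/\bigoplus\tK(B).$$
This map is additive in $\phi$, is invariant under $\approx$, and respects precomposition with homomorphisms.

\begin{thm}[D\u{a}d\u{a}rlat, \cite{Dad04}]\label{dad}
Let $A\in\cT$.
\begin{enumerate}
\item For $B\in\cT$, every positive morphism $\tK(A)\to\tK(B)$ is induced by a nuclear unital homomorphism $A\to B$.
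\item For every finite set $\cF\subseteq A$ and $\eps>0$, there are finite sets $\mathcal G\subseteq A$ and $\mathcal P\subseteq\tK(A)$ and a number $\delta>0$ with the following property. If $B\in\cT$, and two nuclear u.c.p.\ maps $A\to B$ are $\delta$-multiplicative on $\mathcal G$ and induce the same partial map on $\mathcal P$, then they are unitarily equivalent to within $\eps$ on $\cF$.
\end{enumerate}
\end{thm}

Part (1) is the existence statement of Theorem 1.1 of \cite{Dad04}, and part (2) is the local uniqueness theorem on which that theorem rests (for nuclear $A$, see also \cite{DE}). Using cancellation of projections, and applying (2) in corners of $B\otimes\cK$, one obtains
\begin{equation}\label{nuc-unique}
\eta,\theta\text{ nuclear and }\eta_*=\theta_*\quad\Longrightarrow\quad\eta\approx\theta.
\end{equation}

\begin{lem}\label{split}
Let $r$ be a sequence of non-zero projections of $B$.
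\begin{enumerate}
\item Every approximate morphism $\phi$ has a decomposition $\phi\approx\phi'\oplus\lambda$ with $\phi'$ $r$-small and $\lambda$ nuclear.
\item If $\phi\equiv\psi$, there are such decompositions $\phi\approx\phi'\oplus\lambda$ and $\psi\approx\psi'\oplus\mu$, and $r$-small nuclear $\eta$ and $\theta$, such that $\phi'\oplus\eta\approx\psi'\oplus\theta$.
\end{enumerate}
\end{lem}
\begin{proof}
It suffices to prove (2). Let partial isometries $v_n$ implement $\phi\oplus\eta^0\approx\psi\oplus\theta^0$, where $\eta^0$ and $\theta^0$ are nuclear. We may assume that the $n$th terms of these four sequences take values in $\M_{N_n}(B)$, and that $v_n\in\M_{2N_n}(B)$. Take increasing finite sets $\cF_n\ni1$ with dense union in $A$. Apply the TAF property of $B$ to the matrix entries of $v_n$ and of the four images of $\cF_n$. This gives projections $e_n\in B$ with $N_n[e_n]\leq[r_n]$, and finite-dimensional subalgebras $E_n$ with unit $1-e_n$. Put $j_n(b)=e_nbe_n$, and let $L_n\colon B\to E_n$ be compression by $1-e_n$ followed by a conditional expectation. Apply these maps entrywise to matrices. With a small enough tolerance,
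$$\norm{x-j_n(x)-L_n(x)}<1/n$$
for $x=v_n$ and for $x$ in the four images of $\cF_n$.

Let $\phi'$, $\psi'$, $\eta$, $\theta$ be the composites of $\phi$, $\psi$, $\eta^0$, $\theta^0$ with $(j_n)$. Let $\lambda=(L_n\phi_n)$ and $\mu=(L_n\psi_n)$, which are nuclear since their terms factor through finite-dimensional algebras. Small perturbations of $j_n(v_n)$ implement $\phi'\oplus\eta\approx\psi'\oplus\theta$.
\end{proof}

The next lemma uses exactness to factor all nuclear maps through one and the same finite-dimensional piece of $A$.

\begin{lem}\label{factor}
Let $\cF\subseteq A$ be finite and $\eps>0$. There are a finite-dimensional subalgebra $E\subseteq A$ with unit $p$ and a u.c.p.\ map $L\colon A\to E$ such that $\norm{pap-L(a)}<\eps$ for $a\in\cF$, and such that the following holds. Every nuclear c.p.c.\ map $\eta\colon A\to D$, into any C*-algebra $D$, is within $\eps$ on $\cF$ of $\gamma\circ L$ for some c.p.c.\ map $\gamma\colon E\to D$.
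\end{lem}
\begin{proof}
Represent $A\subseteq\mathrm B(H)$ unitally. By exactness there are u.c.p.\ maps $\alpha\colon A\to\M_k$ and $\beta\colon\M_k\to\mathrm B(H)$ such that $\beta\alpha$ is within $\eps/4$ of the inclusion on $\cF$. A nuclear c.p.c.\ map $\eta$ is within $\eps/4$ on $\cF$ of a c.p.c.\ factorization $\beta_1\alpha_1$ through a matrix algebra. Extend $\alpha_1$ to $\mathrm B(H)$ by Arveson's theorem. Then $\eta$ is within $\eps/2$ of $(\beta_1\alpha_1\beta)\circ\alpha$ on $\cF$.

The TAF property gives finite-dimensional subalgebras $E_m\subseteq A$ with units $p_m$, and asymptotically multiplicative u.c.p.\ maps $L_m\colon A\to E_m$ with $p_map_m-L_m(a)\to0$ for all $a$. Let $E_m$ act unitally on a finite-dimensional space $H_m$. Then $(L_m)$ defines a unital representation of $A$ on an ultraproduct of the spaces $H_m$. It is faithful and its range contains no non-zero compact operator, since $A$ is simple, unital and infinite-dimensional. By Glimm's lemma for matrix-valued maps (Section 1.7 of \cite{BO}), its compression by some isometry from $\Comp^k$ is within $\eps/2$ of $\alpha$ on $\cF$. Lift this isometry to isometries $V_m\colon\Comp^k\to H_m$. For some large $m$,
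$$\norm{V_m^*L_m(a)V_m-\alpha(a)}<\eps/2\quad\text{and}\quad\norm{p_map_m-L_m(a)}<\eps,\quad a\in\cF.$$
Take $E=E_m$, $L=L_m$ and $\gamma(x)=\beta_1\alpha_1\beta(V_m^*xV_m)$.
\end{proof}

\begin{lem}\label{absorb}
Let $\lambda$ be a nuclear approximate morphism with $\lambda_n(1)\neq0$ for all $n$. There is a sequence $r$ of non-zero projections of $B$ such that, for every $r$-small nuclear $\eta$, one has $\lambda\approx\eta\oplus\xi$ with $\xi$ nuclear.
\end{lem}
\begin{proof}
First fix $\cF$ and $\eps$, and take $E$, $p$ and $L$ from Lemma \ref{factor}. Represent $E\subseteq\M_d$ unitally so that its minimal projections have rank one. Since $E$ is finite-dimensional, there are homomorphisms $\rho_n\colon E\to B\otimes\cK$ with $\norm{\rho_n-\lambda_n|_E}\to0$. They are eventually injective, because $A$ is simple and $\lambda_n(1)\neq0$. Choose non-zero projections $r_n\in B$ such that $d[r_n]\leq[\rho_n(f)]$ for every minimal projection $f\in E$.

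Let $\eta_n$ be a nuclear c.p.c.\ map such that $q=\eta_n(1)$ is a projection with $[q]\leq[r_n]$. Put $D=q(B\otimes\cK)q$, and let $\gamma\colon E\to D$ be given by Lemma \ref{factor}. Extend $\gamma$ to $\M_d$ using a conditional expectation. Taking the square root of its Choi matrix, we can write
$$\gamma(x)=W^*(x\otimes1_d\otimes q)W$$
for a contraction $W\in\M_{d^2,1}(D)$. The homomorphism $x\mapsto x\otimes1_d\otimes q$ sends each minimal projection of $E$ to a projection of class $d[q]$. So it is equivalent to a direct summand of $\rho_n$, and $\gamma=W'^*\rho_n(\cdot)W'$ for a contraction $W'\in B\otimes\cK$. Thus the contraction $w_n=\lambda_n(p)W'$ satisfies
$$\norm{w_n^*\lambda_n(a)w_n-\eta_n(a)}<3\eps,\quad a\in\cF,$$
for all $n$ beyond a threshold which does not depend on $\eta$.

Now let $\cF$ increase and $\eps$ decrease sufficiently slowly with $n$. We obtain a sequence $r$ such that, for every $r$-small nuclear $\eta$, there are contractions $w_n$ with
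$$w_n^*\lambda_n(a)w_n-\eta_n(a)\to0,\quad a\in A.$$
Replace $w_n$ by a small perturbation of $\lambda_n(1)w_n\eta_n(1)$, so that it is a partial isometry with $w_n^*w_n=\eta_n(1)$ and $w_nw_n^*\leq\lambda_n(1)$. Both $\lambda$ and $\eta$ are asymptotically multiplicative, so expanding $x^*x$ for $x=\lambda_n(a)w_n-w_n\eta_n(a)$ shows that $x\to0$. Hence $w_nw_n^*$ asymptotically commutes with $\lambda_n(A)$. Let $\xi_n$ be the compression of $\lambda_n$ to $\lambda_n(1)-w_nw_n^*$.
\end{proof}

\begin{prop}\label{unique}
Let $\phi$ and $\psi$ be approximate morphisms with $\phi_n(1)=\psi_n(1)=1_B$. If $\phi_*=\psi_*$ and $\phi\equiv\psi$, then $\phi\approx\psi$.
\end{prop}
\begin{proof}
Apply Lemma \ref{split}(1) with a constant sequence of projections different from $1_B$. This gives $\phi\approx\phi^0\oplus\lambda^0$, where $\lambda^0$ is nuclear and $\lambda^0_n(1)\neq0$. Let $r$ be the sequence which Lemma \ref{absorb} provides for $\lambda^0$. Since $\phi^0\equiv\psi$, Lemma \ref{split}(2) gives
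$$\phi^0\approx\phi'\oplus\lambda,\qquad\psi\approx\psi'\oplus\mu,\qquad\phi'\oplus\eta\approx\psi'\oplus\theta,$$
where $\lambda,\mu,\eta,\theta$ are nuclear and $\eta$ is $r$-small. Write $\lambda^0\approx\eta\oplus\xi$ with $\xi$ nuclear. Then
$$\phi\approx\phi'\oplus\eta\oplus\lambda\oplus\xi\approx\psi'\oplus(\theta\oplus\lambda\oplus\xi).$$
It follows that $(\theta\oplus\lambda\oplus\xi)_*=\phi_*-\psi'_*=\psi_*-\psi'_*=\mu_*$. By \eqref{nuc-unique}, $\theta\oplus\lambda\oplus\xi\approx\mu$, and so $\phi\approx\psi'\oplus\mu\approx\psi$.
\end{proof}

\subsection{Classification of homomorphisms}

Keep $A,B\in\cT$. Let $\chi\colon A\to\cL(H_B)$ be a representation which differs from an ample $\sigma$ by compact operators. As $A$ is quasidiagonal, there are finite-rank projections $p_n\in\mathrm B(H)$ which increase to $1$ and asymptotically commute with $\sigma(A)$ (Chapter 7 of \cite{BO}). Then
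\begin{equation}\label{cut}
\chi(a)-p_n\chi(a)p_n-(1-p_n)\sigma(a)(1-p_n)\to0,\quad a\in A.
\end{equation}
We call the approximate morphism $\chi^\flat=(p_n\chi(\cdot)p_n)$ a \emph{truncation} of $\chi$. A subsequence of a truncation is again a truncation. If $\phi\colon A\to B$ is a homomorphism, then $\phi\oplus\sigma$ has the truncation $\phi\oplus\sigma^\flat\equiv\phi$.

\begin{lem}\label{bridge}
Let $\chi$ and $\chi'$ be two such representations, with any truncations $\chi^\flat$ and $\chi'^\flat$. Then $[\chi]=[\chi']$ if and only if $\chi^\flat\equiv\chi'^\flat$.
\end{lem}
\begin{proof}
Let $\sigma'$ and $p_n'$ be the data belonging to $\chi'$.

Suppose that $[\chi]=[\chi']$. Adding an ample summand changes a truncation only by a nuclear summand. So we may assume that $w_n\chi(\cdot)w_n^*\to\chi'$ pointwise for some unitaries $w_n$. Since $w_np_n$ is compact, there is $k(n)\geq n$ with $\|(1-p'_{k(n)})w_np_n\|<1/n$. After a small perturbation of $w_n$, one has $p_n\leq w_n^*p'_{k(n)}w_n$. The compact projections
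$$Q_n=w_n^*p'_{k(n)}w_n-p_n\quad\text{and}\quad Q_n'=p'_{k(n)}-p_n'$$
asymptotically commute with $\chi(A)$ and $\chi'(A)$, and they lie under $1-p_n$ and $1-p_n'$, respectively. By \eqref{cut},
$$\chi^\flat\oplus(Q_n\sigma(\cdot)Q_n)\approx(p'_{k(n)}\chi'(\cdot)p'_{k(n)})\approx\chi'^\flat\oplus(Q_n'\sigma'(\cdot)Q_n').$$
The two added summands are nuclear, so $\chi^\flat\equiv\chi'^\flat$.

For the converse, write $\simeq$ for unitary equivalence of sequences of maps up to errors tending pointwise to zero. We claim that $\theta_n\oplus\sigma\simeq\sigma$ for every asymptotically multiplicative sequence of weakly nuclear c.p.c.\ maps $\theta_n$. Indeed, the Stinespring dilation $\Pi_n$ of the unitization of $\theta_n$ is weakly nuclear, and its off-diagonal corners tend pointwise to zero. So $\Pi_n\simeq\theta_n\oplus\theta_n'$ for some $\theta_n'$, and the infinite multiple $\Pi_n^\infty$ satisfies $\theta_n\oplus\Pi_n^\infty\simeq\Pi_n^\infty$. The claim follows because $\sigma\simeq\Pi_n^\infty\oplus\sigma$ by (KV).

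Now suppose that $\chi^\flat\oplus\eta\approx\chi'^\flat\oplus\theta$ with $\eta$ and $\theta$ nuclear. The claim and \eqref{cut} give
$$\chi\oplus\sigma\simeq\chi_n^\flat\oplus\eta_n\oplus\sigma\simeq\chi_n'^\flat\oplus\theta_n\oplus\sigma\simeq\chi'\oplus\sigma,$$
which says that $[\chi]=[\chi']$.
\end{proof}

\begin{thm}\label{maps}
Let $A,B\in\cT$. The assignment $\phi\mapsto(\tK(\phi),[\phi])$ is a bijection from the approximate unitary equivalence classes of unital homomorphisms $A\to B$ onto the set of all pairs $(\alpha,[\chi])$, where $\alpha\colon\tK(A)\to\tK(B)$ is positive and $\chi$ is an essentially nuclear representation of $A$ over $B$.

If $\alpha$ has a positive inverse and $[\chi]$ is invertible, then $(\alpha,[\chi])$ is induced by an isomorphism.
\end{thm}
\begin{proof}
The assignment is clearly well defined. If $[\phi]=[\psi]$, then $\phi\equiv\psi$ by Lemma \ref{bridge}. So injectivity follows from Proposition \ref{unique}.

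Let $(\alpha,[\chi])$ be given. By Lemma \ref{normal}, we may assume that $\chi$ has a truncation $\chi^\flat$. By Theorem \ref{dad}(1), there are nuclear unital homomorphisms $\nu\colon A\to B$ and $\nu_A\colon A\to A$ with $\tK(\nu)=\alpha$ and $\tK(\nu_A)=\id$. Let $r$ be the sequence which Lemma \ref{absorb} provides for $\nu$, and write $\chi^\flat\approx\chi'\oplus\lambda$ with $\chi'$ $r$-small and $\lambda$ nuclear. Then $\chi'\circ\nu_A$ is $r$-small and nuclear, so
$$\nu\approx(\chi'\circ\nu_A)\oplus\xi$$
with $\xi$ nuclear. Exchange the first summand for $\chi'$, and put
$$\Phi=\chi'\oplus\xi.$$
Then $\Phi\equiv\chi^\flat$, and $\Phi_*=\nu_*$ because $\tK(\nu_A)=\id$. By cancellation we may take $\Phi_n(1)=1_B$.

Any two subsequences of $\Phi$ induce the same map $\nu_*$ on total K-theory. They are also related by $\equiv$, since the corresponding subsequences of $\chi^\flat$ are (Lemma \ref{bridge}). By Proposition \ref{unique}, they are related by $\approx$. Consequently, for any finite $\cF\subseteq A$ and $\eps>0$, the maps $\Phi_m$ and $\Phi_n$ are unitarily equivalent to within $\eps$ on $\cF$ for all large $m$ and $n$. Choosing summable tolerances, we find a subsequence of $\Phi$ which, after conjugation by unitaries, converges pointwise. The limit is a unital homomorphism $\phi\colon A\to B$. It satisfies $\tK(\phi)=\alpha$, and $[\phi]=[\chi]$ by Lemma \ref{bridge}.

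For the last statement, realize the pair and its inverse by $\phi\colon A\to B$ and $\psi\colon B\to A$. By injectivity, $\psi\circ\phi$ and $\phi\circ\psi$ are approximately inner. Elliott's intertwining argument (Corollary 2.3.4 of \cite{RorBook}) gives an isomorphism which is approximately unitarily equivalent to $\phi$.
\end{proof}

By the UCT, an isomorphism of Elliott invariants lifts to a KK-equivalence, and hence to an isomorphism of total K-theory. So Theorem \ref{maps} has the following immediate consequences.

\begin{cor}\label{aut}
Let $A\in\cT$.
\begin{enumerate}
\item The group $\mathrm{Aut}(A)/\overline{\mathrm{Inn}}(A)$ is the direct product of the group of automorphisms of $\tK(A)$ preserving the order and the unit with the group of invertible classes $[\chi]$ of $A$ over $A$. In particular, every automorphism of $\Ell(A)$ is induced by an automorphism of $A$.
\item For non-zero projections $p,q\in A\otimes\cK$, the corners $p(A\otimes\cK)p$ and $q(A\otimes\cK)q$ are isomorphic if and only if some order automorphism of $\Kzero(A)$ takes $[p]$ to $[q]$.
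\end{enumerate}
\end{cor}

\subsection{The two invariants are independent}\label{sec-range}

In this subsection, $A$ is the closure of an increasing union of unital subalgebras $R_n$. We use the following result of Meyer and Nest (Section 2.4 of \cite{MN}).
\begin{itemize}
\item[(MN)] If there are conditional expectations $A\to R_n$, then $A$ is naturally KK-equivalent to the homotopy limit of the $R_n$. In particular, $A$ satisfies the UCT if all $R_n$ do, and a map between two such systems which is a KK-equivalence at each stage is a KK-equivalence in the limit.
\end{itemize}

\begin{lem}\label{taf}
Let $A_0\in\cT$ be a unital subalgebra of $A$. Suppose that for each $n$ there are projections $q_{n,m}\in A_0$, $m\geq n$, commuting with $R_n$, such that
\begin{enumerate}
\item $(1-q_{n,m})R_n\subseteq A_0$;
\item $\tau(q_{n,m})\to0$ as $m\to\infty$, uniformly over the tracial states $\tau$ of $A_0$;
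\item if $0\neq x\in R_n$, then $(1-q_{n,m})x\neq0$ for some $m$.
\end{enumerate}
Then $A$ is simple and TAF.
\end{lem}
\begin{proof}
A non-zero $a\in A^+$ Cuntz dominates a non-zero positive element $x$ of some $R_n$. By (1) and (3), $x$ dominates a non-zero positive element of $A_0$. So $\overline{aAa}$ contains a projection equivalent to a non-zero projection $r\in A_0$. As $A_0$ is simple and unital, $A$ is simple.

Write $r=r_1+r_2$ with non-zero projections $r_1,r_2\in A_0$. Given a finite set $\cF\subseteq R_n$, use (2) to choose $q=q_{n,m}$ subequivalent to $r_1$. Then apply the TAF property of $(1-q)A_0(1-q)$ to $(1-q)\cF$, with a remainder subequivalent to $r_2$.
\end{proof}

\begin{lem}\label{thread}
Suppose that $A,D\in\cC$ and $R_n=\M_{k_n}(D)\oplus B_n'$ with $B_n'$ nuclear, and let $z_n$ be the unit of $\M_{k_n}(D)$. Suppose that the inclusion $R_n\to R_{n+1}$ has the form
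$$x\mapsto v_n(z_nx)v_n^*+\psi_n(x),$$
where $v_n\colon\Comp^{k_n}\to\Comp^{k_{n+1}}$ is an isometry and $\psi_n$ is a homomorphism into $\M_{k_{n+1}}(\Comp)\oplus B'_{n+1}$ orthogonal to $v_nv_n^*$. Then $A\sim D$.
\end{lem}
\begin{proof}
The actions of $R_n$ on $D^{k_n}$ are compatible with the isometries $v_n$. They define a unital representation $\chi$ of $A$ on $\varinjlim D^{k_n}=H_D$. For $x\in R_n$,
\begin{equation}\label{chi-form}
\chi(x)=z_nx\oplus(\text{a scalar operator})\quad\text{on }D^{k_n}\oplus(D^{k_n})^\perp.
\end{equation}
Applying a state of $D$ to the matrix entries of $\chi$ therefore gives a scalar u.c.p.\ map which differs from $\chi$ by compact operators. So $\chi$ is essentially nuclear.

Choose rank-one projections $f_n\in\M_{k_n}(\Comp)$ with $f_{n+1}=v_nf_nv_n^*$, and define $\iota_n\colon D\to A$ by $\iota_n(d)=f_n\otimes d$. Then $\iota_n$ is the direct sum of $\iota_{n+1}$ and a nuclear homomorphism. Hence $[\iota_n]=[\iota_1]$ for all $n$. By \eqref{chi-form}, $[\chi\circ\iota_1]=[\id_D]$.

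Next, $[\iota_1\circ\chi]=[\iota_n\circ\chi]$ by Lemma \ref{category}. By \eqref{chi-form}, the restriction of $\iota_n\circ\chi$ to $R_n$ agrees with the homomorphism $x\mapsto z_nx\in A$ modulo nuclear maps. So does the inclusion $R_n\to A$, because $B_n'$ is nuclear. An ample representation $\sigma$ of $A$ is ample on $R_n$. Thus $(\iota_1\circ\chi)\oplus\sigma$ and $\id_A\oplus\sigma$ are approximately unitarily equivalent on every $R_n$, and hence on $A$.
\end{proof}

To prescribe the K-theory, we find a chain of matrix summands inside a nuclear model. The argument is of a kind familiar from \cite{BK}.

\begin{lem}\label{summands}
Let $A_0\in\cT$ be nuclear, and let $m_1,m_2,\dots$ be positive integers. There is an increasing sequence of unital subalgebras $B_n=\M_{k_n}\oplus B_n'$ of $A_0$ with dense union, together with conditional expectations $\Theta_n\colon A_0\to B_n$, such that the partial embedding $\M_{k_n}\to\M_{k_{n+1}}$ has multiplicity greater than $m_n$.
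\end{lem}
\begin{proof}
Let $(a_i)$ be dense in $A_0$. We construct subalgebras $\M_{k_n}\subseteq A_0$ with units $z_n$, and conditional expectations $\Psi_n$ of $A_0$ onto
$$S_n=\M_{k_n}\oplus(1-z_n)A_0(1-z_n).$$
We require that $S_{n+1}$ contain $G_n=\mathrm C^*(1,\M_{k_1},\dots,\M_{k_n})$, that the multiplicity condition hold, and that $\Psi_{n+1}$ move each of the elements $a_i$ and $\Psi_n\cdots\Psi_l(a_i)$, for $i,l\leq n$, by less than $2^{-n}$. Start with $\M_{k_1}=\Comp1$.

Suppose that $n$ steps are done. The algebra $G_n$ is finite-dimensional, since $G_l=\M_{k_l}\oplus(1-z_l)G_{l-1}$. Choose $m_n+1$ orthogonal non-zero projections under a minimal projection of $\M_{k_n}$, together with elements witnessing that each of them is full in $A_0$. Apply the TAF property to all these elements, to the matrix units of $G_n$, and to the elements listed above. Let $\M_{k_{n+1}}$ be one simple summand of the resulting finite-dimensional algebra. All the elements just mentioned then lie as close to $S_{n+1}$ as we wish. After conjugating by a unitary close to $1$, we have $G_n\subseteq S_{n+1}$. Arveson's theorem gives $\Psi_{n+1}$. The map $z_{n+1}\Psi_{n+1}\colon A_0\to\M_{k_{n+1}}$ is unital and almost multiplicative on the chosen elements. So it sends the $m_n+1$ projections close to orthogonal non-zero projections, and the multiplicity condition follows.

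Put $B_l=\bigcap_{n\geq l}S_n$. Then $\M_{k_l}\subseteq B_l\subseteq S_l$, so $\M_{k_l}$ is a direct summand of $B_l$. For $l<n$ the map $\Psi_n$ is an $\M_{k_l}$-bimodule map, and hence $\Psi_n(S_l)\subseteq S_l$. It follows that the pointwise limit $\Theta_l=\lim_n\Psi_n\cdots\Psi_l$, which exists by our estimates, is a conditional expectation onto $B_l$. The same estimates give $\Theta_l(a_i)\to a_i$ as $l\to\infty$.
\end{proof}

\begin{prop}\label{range}
Let $A_0\in\cT$ be nuclear and let $C\in\cC$. There is $A\in\cT$ with $A\sim C$, containing $A_0$ unitally, such that the inclusion induces an isomorphism $\Ell(A_0)\cong\Ell(A)$.
\end{prop}
\begin{proof}
By Proposition \ref{cover} of the Appendix, there is an RFD algebra $D\in\cC$ which maps onto $C$ with nuclear kernel, and which has a character $\kappa$ that is a KK-equivalence. Choose unital representations $\pi_n\colon D\to\M_{m_n}$ such that every tail of $(\pi_n)$ is separating, and apply Lemma \ref{summands}. The algebras $B_n$ are nuclear, being ranges of conditional expectations on $A_0$. Put
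$$R_n=\M_{k_n}(D)\oplus B_n'\supseteq B_n,$$
and denote also by $\kappa$ the retraction $R_n\to B_n$ induced by the character.

Select $1+m_n$ of the copies of $\M_{k_n}$ inside $\M_{k_{n+1}}$, and let $P_n$ be the sum of their units. Then $P_n\leq z_nz_{n+1}$, and $P_n$ commutes with $B_n$. Define $\Phi_n\colon R_n\to R_{n+1}$ by
$$\Phi_n(x)=\diag\big(z_nx,\,(\id\otimes\pi_n)(z_nx)\big)+(1-P_n)\kappa(x),$$
where the first term lies in $P_n\M_{k_{n+1}}(D)P_n\cong\M_{k_n}\otimes\M_{1+m_n}(D)$. This is a unital embedding which extends the inclusion $B_n\subseteq B_{n+1}$. It has the form required in Lemma \ref{thread}, with $v_n$ the isometry onto the first diagonal block. Let $A=\varinjlim(R_n,\Phi_n)$. Then $A$ is exact and contains $A_0$.

Let $q_{n,n}=z_n$, and for $m>n$ let $q_{n,m}\in\M_{k_m}$ be the range projection of $v_{m-1}\cdots v_n$. By induction on $m$, the projection $q_{n,m}$ commutes with $R_n$, one has $(1-q_{n,m})R_n\subseteq B_m$, and $2[q_{n,m+1}]\leq[q_{n,m}]$ in $\Kzero(A_0)$. For $x\in R_n$, both $(1-z_n)x$ and $(\id\otimes\pi_m)(z_nx)$ occur as direct summands of $(1-q_{n,m+1})x$. By Lemma \ref{taf}, $A$ is simple and TAF.

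The u.c.p.\ map
$$R_{n+1}\ni y\mapsto v_n^*(z_{n+1}y)v_n\oplus(1-z_n)\Theta_n(\kappa(y))\in R_n$$
is a left inverse of $\Phi_n$. Composing these maps gives conditional expectations $A\to R_n$. Each inclusion $B_n\subseteq R_n$ is a KK-equivalence, so by (MN) the inclusion $A_0\subseteq A$ is one too. Thus $A\in\cT$. A projection $p$ over $R_n$ has the same $\Kzero$-class as the projection $\kappa(p)$ over $B_n$, so $\Kzero(A_0)\to\Kzero(A)$ is an order isomorphism. Finally, $A\sim D\sim C$ by Lemmas \ref{thread} and \ref{ideal}.
\end{proof}

\subsection{\texorpdfstring{$\cZ$}{Z}-absorption and central sequences}\label{sec-Z}

\begin{lem}\label{tensorZ}
If $A\in\cT$, then $A\otimes\cZ\in\cT$ and $\Ell(A\otimes\cZ)\cong\Ell(A)$.
\end{lem}
\begin{proof}
The algebra $A\otimes\cZ$ is simple, exact and KK-equivalent to $A$. It has the same Elliott invariant because $\Kzero(A)$ is weakly unperforated (\cite{GJS}). It remains to check the TAF property.

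By Kirchberg's slice lemma (Lemma 4.1.9 of \cite{RorBook}), a non-zero positive element of $A\otimes\cZ$ Cuntz dominates some $a\otimes b\neq0$ with $a,b\geq0$. Choose $N$ such that $1_\cZ$ is dominated by $N$ copies of $b$, and a non-zero projection $r\in A$ such that $N$ copies of $r$ are dominated by $a$. Then $r\otimes1$ is dominated by $a\otimes b$. So it suffices to obtain remainders which are subequivalent to $r\otimes1$.

By Theorem \ref{dad}(1), $A$ has a nuclear unital subalgebra $A_0\in\cT$ such that the inclusion is an isomorphism on $\Ell$. Write $r=r_1+r_2$ with non-zero projections $r_i$. Given finitely many elements $a_i\otimes b_i$, apply the TAF property of $A$ to the $a_i$. This gives a finite-dimensional algebra $E$ with unit $p$, where $1-p$ is subequivalent to $r_1$. By cancellation, after conjugating $A_0$ by a unitary we have $E\subseteq A_0$. Then the elements $pa_ip\otimes b_i$ are close to $pA_0p\otimes\cZ$. This algebra is isomorphic to $pA_0p$ (\cite{MS}), and so it is TAF. Approximate once more inside it, with a remainder subequivalent to $r_2\otimes1$.
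\end{proof}

Let $s$ and $t$ be the free generators of $\mathbf F_2$, and put $S=\{s^{\pm1},t^{\pm1}\}$.

\begin{lem}\label{gap}
Let $A$ and $V$ be unital, let $C=V\otimes\CF$, and let $\chi\colon A\to\cL(C\oplus H_C)$ be a unital representation. Suppose that
\begin{enumerate}
\item for $g=s,t$, the range of $\chi$ contains $(1\otimes g)\oplus T_g$ for some scalar contraction $T_g$;
\item for $v$ in a dense subset of $V$, the range of $\chi$ contains an operator of the form $(v\otimes1)\oplus T$.
\end{enumerate}
If $A$ absorbs $\cZ$, then so does $V$.
\end{lem}
\begin{proof}
Put $T_{g^{-1}}=T_g^*$. Let $\tau$ be the canonical trace, let $\mathbb E=\id\otimes\tau\colon C\to V$, and define a u.c.p.\ map $\Lambda\colon A\to V$ by $\Lambda(x)=\mathbb E(\chi(x)_{11})$. For $y$ in $C$ or in $H_C$, put $\norm y_2=\norm{\mathbb E(y^*y)}^{1/2}$. This is the norm of $y$ in the Hilbert $V$-module $V\otimes\ell^2(\mathbf F_2)$ or $H\otimes V\otimes\ell^2(\mathbf F_2)$, respectively.

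Let $(x_n)$ be a bounded central sequence in $A$, and let $a_n\in C$ and $c_n\in H_C$ be the entries of the first column of $\chi(x_n)$. By (1),
$$ga_ng^{-1}-a_n\to0\quad\text{and}\quad T_gc_ng^{-1}-c_n\to0,\quad g\in S.$$
Recall that $\frac14\sum_{g\in S}g$ has norm $\sqrt3/2$ in the regular representation. The conjugation representation on $\ell^2(\mathbf F_2\setminus\{e\})$ has cyclic stabilizers, so it is weakly contained in the regular one. Hence the map $y\mapsto\frac14\sum_ggyg^{-1}$ has $\norm\cdot_2$-norm at most $\sqrt3/2$ on $\ker\mathbb E$. The map $y\mapsto\frac14\sum_gT_gyg^{-1}$ on $H_C$ obeys the same bound: dilate $T_s$ and $T_t$ to unitaries and use Fell's absorption principle. Therefore $\norm{a_n-\mathbb E(a_n)}_2\to0$ and $\norm{c_n}_2\to0$, and so
$$\Lambda(x_n^*x_n)-\Lambda(x_n)^*\Lambda(x_n)=\mathbb E\big((a_n-\mathbb E(a_n))^*(a_n-\mathbb E(a_n))\big)+\mathbb E(c_n^*c_n)\to0.$$
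The same holds for $(x_n^*)$. By (2), the sequence $(\Lambda(x_n))$ is central in $V$. Thus $\Lambda$ induces a unital homomorphism from the central sequence algebra of $A$ to that of $V$. The lemma follows, since a unital algebra absorbs $\cZ$ exactly when its central sequence algebra contains $\cZ$ unitally (\cite{TW}).
\end{proof}

\begin{prop}\label{Gamma}
There is $A\in\cT$ which does not absorb $\cZ$, and such that for every state $\rho$ of $A$ there is a central sequence of unitaries $(u_n)$ with $\rho(u_n)\to0$.
\end{prop}
\begin{proof}
Let $\ell_i$ be the hyperplane bundle over $\Comp\mathrm P^{2^i}$, let $\mathbf 1$ be the trivial line bundle, and let $V_i$ be the C*-algebra of endomorphisms of $\mathbf 1\oplus\ell_i$. Put $W_n=V_1\otimes\cdots\otimes V_n$ and $V=\bigotimes_{i\geq1}V_i$.

The algebra $V$ does not absorb $\cZ$. We recall the argument, which is that of \cite{Vil} and \cite{HRW}. Let $e\in V_1$ and $f\in\M_2(V_1)$ be the projections onto $\mathbf 1$ and $\ell_1\oplus\ell_1$. Since $f$ has larger rank, $k+1$ copies of $e$ are subequivalent to $k$ copies of $f$ for large $k$. If $V$ absorbed $\cZ$, then by almost unperforation (\cite{Ror04}) $e$ would be subequivalent to $f$ over $V$, and hence over some $W_n$. The bundle $(\ell_1\oplus\ell_1)\otimes\bigotimes_{i=2}^n(\mathbf 1\oplus\ell_i)$ would then contain a trivial line bundle. But its Euler class is
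$$\prod_{I\subseteq\{2,\dots,n\}}\Big(c_1+\sum_{i\in I}c_i\Big)^2\in\mathbb Z[c_1,\dots,c_n]/(c_i^{2^i+1}:1\leq i\leq n),$$
where $c_i$ is the Chern class of $\ell_i$. This is not zero, since the monomial $c_1^2\prod_{i=2}^nc_i^{2^{i-1}}$ has a positive coefficient.

Let $D\in\cC$ be an RFD algebra with a surjection $q\colon D\to\CF$ (Proposition \ref{cover}). Choose unital finite-dimensional representations $\pi_m$ of $W_m\otimes D$ such that, for each $n$, the family $(\pi_m)_{m\geq n}$ separates $W_n\otimes D$. Let $A$ be the limit of the algebras $R_n=\M_{k_n}(W_n\otimes D)$, with $k_1=1$, under the unital maps
$$x\mapsto\diag\big(x\otimes1_{V_{n+1}},\,\pi_n(x),\,\pi_n(x)\big).$$
Lemma \ref{taf} applies with $A_0$ the UHF algebra $\varinjlim\M_{k_m}(\Comp)$ and $q_{n,m}$ the upper left corner of size $k_n$ in $\M_{k_m}(\Comp)$. Compressing to this corner and slicing by states of the $V_i$ gives conditional expectations $A\to R_n$. So $A\in\cT$ by (MN).

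Put $C=V\otimes\CF$. As in the proof of Lemma \ref{thread}, the maps $R_n\to\M_{k_n}(C)$ define a unital representation $\chi$ of $A$ on $\varinjlim C^{k_n}=C\oplus H_C$. The element $e_{11}\otimes w\otimes d\in R_n$ acts as the direct sum of $w\otimes q(d)$ and a scalar operator. By Lemma \ref{gap}, $A$ does not absorb $\cZ$.

Now let $\rho$ be a state of $A$. The algebra $R_n$ commutes with a unital copy of $V_{n+1}\oplus\M_2$ in $R_{n+1}$. On the center of $V_{n+1}$, the functional $\rho$ is given by a finite measure. By Fubini's theorem, almost every hyperplane is null for this measure. So there is a section $\zeta$ of $\ell_{n+1}$ whose zero set is null. Regard $\zeta$ as a bundle map $\mathbf 1\to\ell_{n+1}$, and for $\delta>0$ put
$$x=\frac{\zeta}{\max(|\zeta|,\delta)}\oplus e_{12}\in V_{n+1}\oplus\M_2.$$
Then $x$ is a contraction with $x^2=0$, and $\rho(x^*x+xx^*)>1-n^{-2}$ if $\delta$ is small. After multiplying $x$ by a phase, the self-adjoint contraction $h=x+x^*$ satisfies $\rho(h)=0$. The unitary $u_n=h+\mathrm i(1-h^2)^{1/2}$ commutes with $R_n$, and
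$$|\rho(u_n)|\leq\rho(1-h^2)^{1/2}<1/n.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}]
Part (1) follows from Theorem \ref{maps}, as an isomorphism of Elliott invariants lifts to total K-theory. In part (2) we may take $A_0$ nuclear and apply Proposition \ref{range}. Part (4) is Proposition \ref{Gamma}.

We prove (3). If $A$ absorbs $\cZ$, take $C=A$. Conversely, suppose that $A\sim C$ and $C\cong C\otimes\cZ$. Since $\cZ$ is nuclear, the operation $\phi\mapsto\phi\otimes\id_\cZ$ preserves weak nuclearity, essential nuclearity, agreement modulo nuclear maps, and composition. Hence $A\otimes\cZ\sim C\otimes\cZ\cong C\sim A$. By Lemma \ref{tensorZ} and part (1), $A\otimes\cZ\cong A$.

Finally, let $A\sim C=V\otimes\CF$. If $V$ absorbs $\cZ$, then so does $C$, and hence so does $A$. For the converse, part (1) allows us to assume that $A$ is the algebra constructed in Proposition \ref{range}, from a surjection $q\colon D\to C$. With $\chi$ and $\iota_1$ as in the proof of Lemma \ref{thread}, the unital representation $q\circ\chi$ sends $\iota_1(d)$ to the direct sum of $q(d)$ and a scalar operator. As contractions in $C$ lift to contractions in $D$, Lemma \ref{gap} applies. So if $A$ absorbs $\cZ$, then $V$ does.
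\end{proof}

\appendix

\section{Residually finite-dimensional covers}

The appendix of \cite{NW}, by Eckhardt, discusses exact RFD algebras with a given quotient. We need a cover which has, in addition, a nuclear kernel and trivial K-theory.

\begin{prop}\label{cover}
For every $C\in\cC$ there is an RFD algebra $D\in\cC$ which maps onto $C$ with nuclear kernel, and which has a character that is a KK-equivalence.
\end{prop}
\begin{proof}
By the UCT, $C$ is KK-equivalent to a stable Kirchberg algebra $N$. As $C$ is exact, Kirchberg's existence theorem (Theorem A of \cite{Gabe}) realizes this KK-equivalence by an embedding $C\subseteq N$.

The cone over $N$ is quasidiagonal (\cite{Voi}), so it embeds into some $\prod\M_{n_i}/\bigoplus\M_{n_i}$. Its preimage $N_1$ in $\prod\M_{n_i}$ is nuclear and RFD, and maps onto $N$. The cone $N_2$ over $N_1$ is nuclear, RFD and contractible, and it also maps onto $N$. Let $I$ be the kernel of $N_2\to N$, which is nuclear, and let $D_0\subseteq N_2$ be the preimage of $C$. Then $D_0$ is exact and RFD. By the Choi--Effros lifting theorem, both of the extensions
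$$0\to I\to D_0\to C\to0\quad\text{and}\quad0\to I\to N_2\to N\to0$$
are semisplit. By the five lemma, the inclusion $D_0\subseteq N_2$ is a KK-equivalence. So $D_0$ is KK-equivalent to $0$.

Let $D$ be obtained from $D_0$ by adjoining a unit. Its canonical character is a KK-equivalence, so $D\in\cC$. The kernel of the unital surjection $D\to C$ is an extension of $\Comp$ by $I$, and hence it is nuclear.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BK} B. Blackadar and E. Kirchberg, \emph{Inner quasidiagonality and strong NF algebras}, Pacific J. Math. 198 (2001), 307--329.

\bibitem{BO} N. P. Brown and N. Ozawa, \emph{C*-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.

\bibitem{Cuntz} J. Cuntz, \emph{K-theoretic amenability for discrete groups}, J. Reine Angew. Math. 344 (1983), 180--195.

\bibitem{Dad00} M. D\u{a}d\u{a}rlat, \emph{Nonnuclear subalgebras of AF algebras}, Amer. J. Math. 122 (2000), 581--597.

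\bibitem{Dad04} M. D\u{a}d\u{a}rlat, \emph{Morphisms of simple tracially AF algebras}, Internat. J. Math. 15 (2004), 919--957.

\bibitem{DE} M. D\u{a}d\u{a}rlat and S. Eilers, \emph{On the classification of nuclear C*-algebras}, Proc. London Math. Soc. 85 (2002), 168--210.

\bibitem{DL} M. D\u{a}d\u{a}rlat and T. A. Loring, \emph{A universal multicoefficient theorem for the Kasparov groups}, Duke Math. J. 84 (1996), 355--377.

\bibitem{EH} E. G. Effros and U. Haagerup, \emph{Lifting problems and local reflexivity for C*-algebras}, Duke Math. J. 52 (1985), 103--128.

\bibitem{EG} G. A. Elliott and G. Gong, \emph{On the classification of C*-algebras of real rank zero, II}, Ann. of Math. 144 (1996), 497--610.

\bibitem{ELN} G. A. Elliott, C. G. Li and Z. Niu, \emph{Classification of reduced free products of nuclear C*-algebras}, arXiv:2610.36459.

\bibitem{FL} X. Fu and H. Lin, \emph{Nonamenable simple C*-algebras with tracial approximation}, Forum Math. Sigma 10 (2022).

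\bibitem{Gabe} J. Gabe, \emph{Classification of $\mathcal O_\infty$-stable C*-algebras}, Mem. Amer. Math. Soc. 293 (2024).

\bibitem{GJS} G. Gong, X. Jiang and H. Su, \emph{Obstructions to $\cZ$-stability for unital simple C*-algebras}, Canad. Math. Bull. 43 (2000), 418--426.

\bibitem{HP} I. Hirshberg and N. C. Phillips, \emph{An isomorphism theorem for infinite reduced free products}, arXiv:2602.10220.

\bibitem{HRW} I. Hirshberg, M. R{\o}rdam and W. Winter, \emph{$C_0(X)$-algebras, stability and strongly self-absorbing C*-algebras}, Math. Ann. 339 (2007), 695--732.

\bibitem{Kas} G. G. Kasparov, \emph{Hilbert C*-modules: theorems of Stinespring and Voiculescu}, J. Operator Theory 4 (1980), 133--150.

\bibitem{KN} D. Kucerovsky and P. W. Ng, \emph{The corona factorization property and approximate unitary equivalence}, Houston J. Math. 32 (2006), 531--550.

\bibitem{LinTAF} H. Lin, \emph{Tracially AF C*-algebras}, Trans. Amer. Math. Soc. 353 (2001), 693--722.

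\bibitem{LinBook} H. Lin, \emph{An introduction to the classification of amenable C*-algebras}, World Scientific, 2001.

\bibitem{LinDuke} H. Lin, \emph{Classification of simple C*-algebras of tracial topological rank zero}, Duke Math. J. 125 (2004), 91--119.

\bibitem{MS} H. Matui and Y. Sato, \emph{Strict comparison and $\cZ$-absorption of nuclear C*-algebras}, Acta Math. 209 (2012), 179--196.

\bibitem{MN} R. Meyer and R. Nest, \emph{The Baum--Connes conjecture via localisation of categories}, Topology 45 (2006), 209--259.

\bibitem{MA} M. Moradi and M. Amini, \emph{On locally finite-dimensional traces II}, arXiv:2606.13924.

\bibitem{Naw} N. Nawata, \emph{Tensor products of the Razak--Jacelon algebra and reduced free group C*-algebras}, arXiv:2612.03081.

\bibitem{NW} Z. Niu and Q. Wang, \emph{A tracially AF algebra which is not $\cZ$-absorbing}, with an appendix by C. Eckhardt, M\"unster J. Math. 14 (2021), 41--57.

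\bibitem{RorBook} M. R{\o}rdam, \emph{Classification of nuclear, simple C*-algebras}, Encyclopaedia Math. Sci. 126, Springer, 2002, 1--145.

\bibitem{Ror04} M. R{\o}rdam, \emph{The stable and the real rank of $\cZ$-absorbing C*-algebras}, Internat. J. Math. 15 (2004), 1065--1084.

\bibitem{Shl} D. Shlyakhtenko, \emph{On the isomorphism of semicircular algebras: free complementation in free group factors}, arXiv:2610.19590.

\bibitem{Sk} G. Skandalis, \emph{Une notion de nucl\'earit\'e en K-th\'eorie (d'apr\`es J. Cuntz)}, K-Theory 1 (1988), 549--573.

\bibitem{TW} A. S. Toms and W. Winter, \emph{Strongly self-absorbing C*-algebras}, Trans. Amer. Math. Soc. 359 (2007), 3999--4029.

\bibitem{Vil} J. Villadsen, \emph{Simple C*-algebras with perforation}, J. Funct. Anal. 154 (1998), 110--116.

\bibitem{Voi} D. Voiculescu, \emph{A note on quasi-diagonal C*-algebras and homotopy}, Duke Math. J. 62 (1991), 267--271.

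\end{thebibliography}

\end{document}
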